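\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\wt}{\widetilde}

\title[The finite symmetries of a closed manifold]
{Which collections of finite groups are the symmetries of a closed manifold?}
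\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the collections of finite groups that occur as the collection of
\emph{all} finite groups acting smoothly and effectively on a closed manifold with
Jordan diffeomorphism group. They are the nonempty, recursively enumerable collections
which are closed under taking subgroups and whose members have abelian subgroups of
bounded index and bounded rank. We deduce that: (1) the sets of orders of periodic
diffeomorphisms of closed manifolds are exactly the nonempty recursively enumerable sets
closed under taking divisors, and all of them occur in dimension $5$, and (2) there is
a single closed $5$-manifold for which no algorithm decides which finite groups act on it.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

For a closed smooth manifold $X$, let $\gG(X)$ be the collection of finite groups that act
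smoothly and effectively on $X$. Describing $\gG(X)$ is a fundamental problem in
transformation groups. It is the question behind the paper \cite{MSC} of Mundet i Riera and
S\'aez-Calvo, who found restrictions on $\gG(X)$ valid for every closed $4$-manifold.
Such results lead one to ask what the complete list of general restrictions is. In other
words, which collections of finite groups are of the form $\gG(X)$?

In this paper we answer this question for the manifolds whose diffeomorphism group is Jordan.
A group is \emph{Jordan} if its finite subgroups have abelian subgroups of uniformly
bounded index. Following \cite{MT,MSC}, a collection $\cC$ of finite groups
\emph{satisfies $\jJ(C,d)$} if every member of $\cC$ contains, with index at most $C$, an abelian
subgroup generated by $d$ elements. We call $\cC$ \emph{recursively enumerable} if some
algorithm lists the multiplication tables of its members.

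\begin{theorem}
\label{thm:main}
Let $\cC$ be a nonempty collection of finite groups. There exists a closed smooth manifold $X$
such that $\Diff(X)$ is Jordan and $\gG(X)=\cC$ if and only if:
\begin{enumerate}
\item $\cC$ is closed under taking subgroups,
\item $\cC$ satisfies $\jJ(C,d)$ for some $C$ and $d$,
\item $\cC$ is recursively enumerable.
\end{enumerate}
If these conditions hold, then in every dimension above a bound depending only on $C$ and $d$
one can choose $X$ so that every group in $\cC$ acts smoothly and freely on $X$, and no
other finite group acts effectively on $X$, even by homeomorphisms.
\end{theorem}

For abelian groups the answer needs no hypothesis on the manifold.

\begin{theorem}
\label{thm:abelian}
A nonempty collection of finite abelian groups is the collection of abelian members of $\gG(X)$
for some closed smooth manifold $X$ if and only if it is closed under taking subgroups, it is
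recursively enumerable, and its members can be generated by a bounded number of elements.
\end{theorem}
\begin{proof}
The conditions are necessary by Theorem \ref{thm:MS} and Lemma \ref{lemma:re} below, and
sufficient by Theorem \ref{thm:main}.
\end{proof}

For cyclic groups every possibility appears already in dimension $5$.

\begin{theorem}
\label{thm:orders}
Let $n\geq 5$. A nonempty set $\nN$ of positive integers is the set of orders of the periodic
diffeomorphisms of some closed smooth $n$-manifold $X$ if and only if $\nN$ is recursively
enumerable and closed under taking divisors. In that case $X$ can be chosen so that the finite
groups acting effectively on it, smoothly or continuously, are exactly the groups $\ZZ/k$
with $k\in\nN$.
\end{theorem}

For example, there is a closed $5$-manifold with periodic diffeomorphisms of every prime order
and of no composite order. There is another whose nontrivial finite symmetry groups are the
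groups $\ZZ/p$ with $p$ a prime congruent to $1$ modulo $4$. It also follows that the
problem of determining the finite groups that act on a given manifold is, in general, unsolvable.

\begin{theorem}
\label{thm:undecidable}
There exists a closed smooth $5$-manifold $X$ for which no algorithm decides, given a prime $p$,
whether $\ZZ/p$ acts effectively on $X$. This holds both for smooth and for continuous actions.
\end{theorem}
\begin{proof}
Take a set of primes which is recursively enumerable and not recursive, add $1$ to it, and apply
Theorem \ref{thm:orders}.
\end{proof}

The manifold in Theorem \ref{thm:undecidable} is fixed once and for all. Only the prime varies.

\subsection{Jordan property}

Ghys asked whether $\Diff(X)$ is Jordan for every closed manifold $X$. The answer is
affirmative if $\dim X\leq 3$ (see \cite{Zi} and the survey \cite{M2}), if $X$ is a homology
sphere or has nonzero Euler characteristic \cite{M1}, and if $X$ is an oriented $4$-manifold with
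nonzero signature or with $b_2=0$ \cite{MSC}. Csik\'os, Pyber and Szab\'o showed that it is
negative for $T^2\times S^2$ \cite{CPS1}. Later they proved that finite groups acting on a closed
manifold always have nilpotent subgroups of bounded index \cite{CPS2}, which for smooth actions
in dimension $4$ had been established in \cite{MSC}.

By Theorem \ref{thm:main}, when Ghys's question has an affirmative answer, nothing further can be
said in general about the isomorphism types of the groups that act, apart from
the bound of Mann and Su on their rank and recursive enumerability.

\begin{remark}
Two questions are not settled here. We do not characterize $\gG(X)$ when $\Diff(X)$ is not
Jordan, except for its abelian members. We also do not know whether Theorems \ref{thm:orders}
and \ref{thm:undecidable} hold in dimension $4$.
\end{remark}

\subsection{Earlier realization results}

By a theorem of Borel (see \cite{CR}) and Mostow rigidity, a finite group acts effectively
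on a closed hyperbolic manifold of dimension at least $3$ if and only if it embeds in the isometry
group. Belolipetsky and Lubotzky \cite{BL}, extending work of Greenberg and Kojima, realized
every finite group as such an isometry group. This gives the case of Theorem \ref{thm:main} in
which $\cC$ consists of the subgroups of one finite group, and we use their theorem
for the trivial group.

For infinite collections, D.~R.~Szab\'o \cite{Sz} constructed for each $r$ a closed manifold on
which all finite nilpotent groups of class at most $2$ and rank at most $r$ act. That
result does not determine which other groups act. Closed manifolds with actions of arbitrarily
large cyclic groups and with no circle action are provided by mapping tori of Cappell, Weinberger
and Yan \cite{CWY} (see \cite[\S 3]{M2}). These are the closest precedent for our
construction. An algebraic counterpart of Theorem \ref{thm:orders} is Chiodo's description
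\cite{Chi} of the sets of orders of torsion elements in finitely presented groups. There the
answer involves the larger class of $\Sigma^0_2$ sets.

\subsection{Main ideas of the proofs}

Let $B$ and $Y$ be closed $m$-manifolds, let $H=\pi_1(B)$, and let $f$ be a map from the torus
$T=\RR^r/\ZZ^r$ to $B$. Attaching $Y$ to $B$ by connected sum at the moving point $f(\tau)$
gives a bundle $X\to T$. Suppose that a finite group $G$ acts freely on $T$ and that $f$ is
homotopic to a $G$-invariant map. Then the bundle is pulled back from $T/G$, so $G$ acts freely
on $X$. For $r=1$ this says that $\ZZ/k$ acts on $X$ whenever the loop $f$ has a $k$-th root in $H$.
In this way the roots of a single element of a finitely presented group become symmetries of a
single manifold.

Conversely, let $L=f_*(\ZZ^r)$. For suitably rigid $H$ and $Y$ we prove that every finite group
acting on $X$ has the form $Q/L$, where $L\trianglelefteq Q\leq H$. So we need a group $H$
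in which the finite extensions of $L$ are prescribed by $\cC$.

It is not enough to amalgamate the desired extensions and apply Higman's embedding theorem.
The embedding may create new extensions. Moreover, if $r\geq 2$ the homotopy class of $f$ is
not determined by $f_*$, and the infinitely many homotopies we need must all fit in one finite
complex. We therefore apply Higman's theorem only to prescribe roots of single elements.
We use a family of tori, indexed by the elements $u$ of a free group, which are all homotopic for
an elementary reason. The label $u$ determines a candidate extension of $L$. The coordinate
circles of the corresponding torus are given roots of all orders if the candidate is allowed
by $\cC$, and no proper roots otherwise.

Section \ref{s:first} proves the necessity of the conditions and reduces their sufficiency to a
statement about groups acting freely on $T$. Sections \ref{s:roots}, \ref{s:lattice} and
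\ref{s:rigid} construct $H$. Section \ref{s:sums} constructs $X$ and the actions on it,
and Section \ref{s:actions} shows that no other finite group acts.
Section \ref{s:proofs} completes the proofs.

\subsection{Conventions and notation}

Manifolds are smooth, connected and of positive dimension. Collections of groups are closed
under isomorphism. A \emph{recursive presentation} has countably many generators and a recursively
enumerable set of relations. A subgroup $A\leq G$ is \emph{malnormal} if $A\cap gAg^{-1}=1$ for all
$g\notin A$. Free factors are malnormal. The standard basis of $\ZZ^r$ is
$\epsilon_1,\dots,\epsilon_r$.

We use Bass--Serre theory \cite{Se} freely. The following remark will be needed several times.

\begin{itemize}
\item[($\star$)] Let a group act on a tree, and let $A$ be a subgroup that fixes a vertex $v$ and meets
the stabilizer of each edge at $v$ trivially. Then $v$ is the only vertex fixed by a nontrivial
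element of $A$. Hence $A\cap gAg^{-1}\neq 1$ implies $gv=v$.
\end{itemize}

\section{First simplifications}
\label{s:first}

\subsection{Necessary conditions}

\begin{theorem}[Mann--Su \cite{MS}]
\label{thm:MS}
For each closed manifold $X$ there is an integer $d$ such that every finite abelian group acting
effectively on $X$ is generated by $d$ elements.
\end{theorem}

\begin{lemma}
\label{lemma:re}
For any closed manifold $X$ the collection $\gG(X)$ is recursively enumerable.
\end{lemma}
\begin{proof}
A Nash submanifold of $\RR^k$ is a smooth submanifold which is a semialgebraic set.
We use three known facts.
\begin{enumerate}
\item A closed manifold with a smooth action of a finite group is equivariantly
diffeomorphic to an invariant Nash submanifold of a linear representation \cite{Ka}.
\item A compact Nash submanifold is diffeomorphic to one defined over the real algebraic
numbers \cite{CS}.
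\item A $C^1$ action of a finite group on a closed manifold is $C^1$-conjugate to a smooth
action \cite{Pa}.
\end{enumerate}
By (1) and (2) we may assume that $X\subset\RR^k$ is a Nash submanifold defined over the real
algebraic numbers. Let $G\in\gG(X)$, and let $X'$ be a model for the action as in (1).
Approximating a diffeomorphism $X'\to X$ in the $C^1$ topology by a polynomial map, and composing with the nearest point
projection to $X$, we obtain a semialgebraic diffeomorphism $X'\to X$. So $G$ acts effectively on $X$
by semialgebraic $C^1$ maps. Conversely, by (3) any finite group with such an action is in $\gG(X)$.

Given $G$ and $j$, consider the statement that $G$ acts effectively on $X$ by $C^1$ maps whose graphs
are defined by sign conditions on at most $j$ polynomials of degree at most $j$. This is a
first order sentence about $\RR$ with fixed algebraic parameters, so it can be decided by Tarski's
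algorithm. Running over all pairs $(G,j)$ we enumerate $\gG(X)$.
\end{proof}

\subsection{Reduction to free actions on a torus}

The group $(\QQ/\ZZ)^r\rtimes S_r$ acts on $T=\RR^r/\ZZ^r$ by translations and permutations of
the coordinates. We call a finite subgroup of it \emph{$r$-admissible} if it acts freely on $T$.

\begin{lemma}
\label{lemma:admissible}
Given $C$ and $d$ there is an integer $r$ such that every member of a collection satisfying
$\jJ(C,d)$ is isomorphic to an $r$-admissible group.
\end{lemma}
\begin{proof}
Any such group $G$ has a normal abelian subgroup $A$ of index at most $C!$ generated by $d$ elements.
For a subgroup $A\leq G'\leq G$ and a character $\chi:G'\to\QQ/\ZZ$ let
$$T_\chi=\{\tau:G\to\RR/\ZZ\mid \tau(gx)=\tau(x)+\chi(g)\text{ for all }g\in G',\ x\in G\},$$
with the action $(g\tau)(x)=\tau(xg)$ of $G$. Evaluation at coset representatives identifies
$T_\chi$ with a torus of dimension $[G:G']$, on which $G$ acts by permutations and rational
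translations. An element $g\in G'$ adds $\chi(g)$ to $\tau(1)$, so it has no fixed point if
$\chi(g)\neq 0$.

Take $d$ characters of $A$ with trivial common kernel. For each cyclic subgroup of $G/A$, take
also a character of its preimage with kernel $A$. Then $G$ acts freely on the product of the
corresponding tori, whose dimension is at most $r=(d+C!)\,C!$. We add circles with trivial action
to reach dimension $r$.
\end{proof}

Sections \ref{s:roots} to \ref{s:actions} are devoted to the following result.

\begin{theorem}
\label{thm:realization}
For each $r\geq 1$ there is an integer $m_0(r)\geq 4$, with $m_0(1)=4$, that has the following property.
Let $\cC$ be a nonempty recursively enumerable collection, closed under taking subgroups,
whose members are isomorphic to $r$-admissible groups. For every $m\geq m_0(r)$ there is a
closed $(m+r)$-manifold $X$ such that:
\begin{enumerate}
\item every member of $\cC$ acts smoothly and freely on $X$,
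\item every finite group acting continuously and effectively on $X$ belongs to $\cC$.
\end{enumerate}
\end{theorem}

\section{Prescribing roots in finitely presented groups}
\label{s:roots}

We use Higman's embedding theorem \cite{Hi} in the following form.

\begin{theorem}[{see \cite[Theorem 2.2]{Chi}}]
\label{thm:Higman}
Every torsion-free group with a recursive presentation embeds in a torsion-free finitely
presented group.
\end{theorem}

To control conjugacy in the larger group we combine this with two classical constructions,
the embedding of Higman, Neumann and Neumann and Higman's rope trick (see \cite[Chapter IV]{LS}).

\begin{lemma}
\label{lemma:embedding}
Let $A$ be a torsion-free group with a recursive presentation. There is a torsion-free finitely
presented group $E$ containing a direct product $U\times A$, in such a way that $A\leq[E,E]$ and
every $e\in E$ with $A\cap eAe^{-1}\neq 1$ belongs to $U\times A$.
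\end{lemma}
\begin{proof}
Let $g_1,g_2,\dots$ be the generators of $A$, and put $y_i=x^iyx^{-i}$ in the free group $\la x,y\ra$.
The retraction $A*\la x,y\ra\to\la x,y\ra$ shows that each of the families $(y_i)$ and $(g_iy_i)$
freely generates a subgroup which meets all conjugates of $A$ trivially. Form the HNN extension
$$A'=\la A*\la x,y\ra,\,t\mid ty_it^{-1}=g_iy_i\text{ for all }i\ra.$$
It is torsion-free, recursively presented, and generated by $x,y,t$. Each $g_i$ is a commutator in
$A'$. By ($\star$) and the malnormality of free factors, $A$ is malnormal in $A'$.

Write $A'=F/J$, where $F$ is free on $x,y,t$, and let $D=F*_JF$. Let $\phi:D\to A'$ be the quotient map
on the first copy of $F$ and the trivial map on the second. The group $D$ is torsion-free and
recursively presented, so it embeds in a torsion-free finitely presented group $U$. Define
$$E=\la U\times A',\,s\mid s(\delta,1)s^{-1}=(\delta,\phi(\delta))\text{ for all }\delta\in D\ra.$$
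This HNN extension is torsion-free.

To see that $E$ is finitely presented, keep only the relations of $U$, the relations saying that
$x,y,t$ commute with the generators of $U$, and the conjugation relations for the six generators
of $D$. A word $w\in J$ represents the same element $\delta\in U$ in both copies of $F$. The
relations we kept give both $s\delta s^{-1}=\delta\, w(x,y,t)$ and $s\delta s^{-1}=\delta$. Hence they
imply the relations of $A'$, and then all the relations of $E$.

The two associated subgroups meet the normal subgroup $A'$ of $U\times A'$ trivially.
By ($\star$), if $A\cap eAe^{-1}\neq 1$ then $e\in U\times A'$. Since $A$ is malnormal in $A'$, we get
$e\in U\times A$.
\end{proof}

Let $\Phi$ be the free group on $b_1,\dots,b_\nu$, and let $\widehat P=\la a_1,\dots,a_r\ra*\Phi$ be the free
group with $r$ more generators. For $1\leq j\leq r$ and $u\in\Phi$ put
$$P_j=\la a_j\ra*\Phi,\qquad w_{u,j}=a_ju\in P_j.$$

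\begin{lemma}
\label{lemma:roots}
Let $S\subseteq\Phi$ be recursively enumerable. There is a torsion-free finitely presented group $E$
containing a direct product $U\times\widehat P$, with $\widehat P\leq[E,E]$, such that:
\begin{enumerate}
\item if $u\in S$ and $k\geq 1$, there is some $c\in E$ such that $c^k$ is conjugate to each of
$w_{u,1},\dots,w_{u,r}$;
\item if $p\in P_i$ is conjugate in $E$ to $w_{u,j}$, then $p$ is conjugate in $P_i$ to $w_{u,i}$;
\item if $u\notin S$ and $e\in E$ satisfies $e\la w_{u,j}\ra e^{-1}=\la w_{u,i}\ra$, then $i=j$ and
$e\in U\times\la w_{u,j}\ra$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\la w_{u,j}\ra$ is a free factor of $\widehat P$, so it is malnormal. Nontrivial powers of
$w_{u,j}$ and $w_{v,i}$ are conjugate in $\widehat P$ only if $(u,j)=(v,i)$. Indeed, exponent sums show
that $i=j$ and that the exponents agree, and comparing cyclically reduced words then gives $u=v$.

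Consider a graph of groups with one vertex carrying $\widehat P$ and, for each $u\in S$, a vertex
carrying a copy $\QQ_u$ of $\QQ$. Join $\QQ_u$ to $\widehat P$ by $r$ edges with infinite cyclic groups,
the $j$-th of which identifies $1\in\QQ_u$ with $w_{u,j}$. The fundamental group $A$ is
torsion-free, and it has a recursive presentation because $S$ is recursively enumerable.
Let $E$ and $U$ be given by Lemma \ref{lemma:embedding}. Then (1) holds with $c=1/k\in\QQ_u$.

By the first paragraph, in the Bass--Serre tree of $A$ the element $w=w_{u,j}$ fixes no edge at the base
vertex if $u\notin S$, and it fixes exactly one if $u\in S$. In the first case $w$ fixes only the base
vertex. In the second case $w$ fixes all edges at an adjacent vertex of type $\QQ_u$. At the other end of each
of these edges $w$ represents the conjugacy class of some $w_{u,l}$ in $\widehat P$, so it fixes no
further edge. In both cases, an element of $\widehat P$ which is conjugate to $w$ in $A$ is conjugate in
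$\widehat P$ to some $w_{u,l}$.

By Lemma \ref{lemma:embedding}, the conjugating elements in (2) and (3) lie in $U\times A$. So in (2)
the element $p$ is conjugate in $\widehat P$ to some $w_{u,l}$. Exponent sums give $l=i$, and the
retraction $\widehat P\to P_i$ gives conjugacy in $P_i$. In (3), the component of $e$ in $A$ fixes the base
vertex, so it lies in $\widehat P$, and the first paragraph applies.
\end{proof}

\section{Finite extensions of a lattice}
\label{s:lattice}

From now on $r$ and $\cC$ are as in Theorem \ref{thm:realization}.

\subsection{Labels}

For an $r$-admissible group $G$, let $\Gamma_G$ be its preimage in $\QQ^r\rtimes S_r$. This is the
fundamental group of the flat manifold $T/G$, and $\Gamma_G/\ZZ^r=G$. By Bieberbach's theorems
\cite{Cha}, the fundamental groups of closed flat $r$-manifolds fall into finitely many isomorphism
classes, and isomorphisms between them take translations to translations. Let
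$\Gamma_1,\dots,\Gamma_s$ represent these classes. Put
$$\Gamma=\Gamma_1\times\dots\times\Gamma_s,$$
and let $\Lambda\leq\Gamma$ be the product of the translation lattices. The group $\Gamma$ is torsion-free.

Choose a surjective homomorphism
$$\Phi\to\Hom(\ZZ^r,\Lambda),\qquad u\mapsto M_u,$$
where $\Phi$ is free on $b_1,\dots,b_\nu$. We say that $u$ is a \emph{label} of the
$r$-admissible group $G$ if, for some $i$, there is an isomorphism $\theta:\Gamma_G\to\Gamma_i\leq\Gamma$
whose restriction to $\ZZ^r$ is $M_u$. Every $r$-admissible group has a label.

Let $S\subseteq\Phi$ be the set of labels of the $r$-admissible groups that belong to $\cC$.
It is recursively enumerable: we can list these groups $G$, compute finite presentations of the
groups $\Gamma_G$, and list the isomorphisms between two finitely presented groups.
Let $E$ and $U$ be given by Lemma \ref{lemma:roots} for this set $S$.

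\subsection{The group $H_0$}

Let $P=P_1\times\dots\times P_r\leq E^r$. Define $\mu:P\to\Lambda$ on the factor $P_j$ by
$\mu(a_j)=0$ and $\mu(u)=M_u(\epsilon_j)$ for $u\in\Phi$. Let $\varphi_u$ be the automorphism of $P$ which, on
each factor $P_j$, sends $a_j$ to $a_ju$ and fixes $\Phi$. Then $u\mapsto\varphi_u$ is an action of
$\Phi$ on $P$. Define
$$V=(E^r\rtimes S_r)\times\Gamma,\qquad V'=P\rtimes_\varphi\Phi,\qquad H_0=V*_PV',$$
where $P$ is embedded in $V$ by $p\mapsto(p,\mu(p))$. The group $H_0$ is finitely presented.
The order of any of its torsion elements divides $r!$, because $V'$ and $E^r\times\Gamma$ are torsion-free.

Define monomorphisms $f_u:\ZZ^r\to P$ by $f_u(\epsilon_j)=w_{u,j}\in P_j$, and let $L_u=f_u(\ZZ^r)$. We have
\begin{equation}
\label{eq:labels}
\mu\circ f_u=M_u,\qquad \varphi_v\circ f_u=f_{vu}.
\end{equation}
We write $L=L_1$, where $1\in\Phi$ is the empty word. Since $M_1=0$ and $a_j\in[E,E]$,
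\begin{equation}
\label{eq:commutator}
L\leq[H_0,H_0].
\end{equation}

\begin{lemma}
\label{lemma:conjugates}
Let $\lL$ be the set of all $P$-conjugates of the groups $L_u$, $u\in\Phi$.
Every conjugate of $L$ in $H_0$ which is contained in $P$ belongs to $\lL$.
\end{lemma}
\begin{proof}
We first show that if $L'\in\lL$ and $h\in V\cup V'$ satisfy $h^{-1}L'h\leq P$, then $h^{-1}L'h\in\lL$.
For $h\in V'$ this follows from (\ref{eq:labels}). Let $h\in V$, and let $L'$ be $P$-conjugate to $L_u$.
The projection of $h^{-1}L'h$ to $E^r$ has the form $\la p_1\ra\times\dots\times\la p_r\ra$, where each
$p_i\in P_i$ is conjugate in $E$ to some $w_{u,j}$. By (2) in Lemma \ref{lemma:roots}, $p_i$ is
conjugate in $P_i$ to $w_{u,i}$. Since $P$ projects injectively to $E^r$, the group $h^{-1}L'h$ is
$P$-conjugate to $L_u$.

Now suppose that $g^{-1}Lg\leq P$. In the Bass--Serre tree of $H_0$ the group $L$ fixes the edges $P$ and $gP$,
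and hence the path between them. The edges of this path can be written $g_0P,\dots,g_kP$, with $g_0=1$,
$g_k=g$ and $g_i^{-1}g_{i+1}\in V\cup V'$. By induction $g_i^{-1}Lg_i\in\lL$ for all $i$.
\end{proof}

\begin{lemma}
\label{lemma:extensions}
If $Q\leq H_0$ contains $L$ as a normal subgroup of finite index, then $Q/L\in\cC$.
\end{lemma}
\begin{proof}
The group $Q$ has a finite orbit in the Bass--Serre tree, so it fixes a vertex. Since $L$ also fixes the
base edge, it fixes an edge at that vertex. Conjugating and using Lemma \ref{lemma:conjugates}, we may
replace $L$ by some $L_u$ and assume that $Q\leq V'$ or $Q\leq V$. We distinguish three cases.

Suppose that $Q\leq V'$. The image of $Q$ in $\Phi$ is finite, hence trivial, so $Q\leq P$. An element of
$P_j$ with a nontrivial power in the free factor $\la w_{u,j}\ra$ lies in that factor. So $Q=L_u$.

Suppose that $Q\leq V$ and $u\notin S$. Any $g\in Q$ normalizes $L_u$. By (3) in Lemma \ref{lemma:roots}, the
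image of $g$ in $S_r$ is trivial and its $j$-th coordinate in $E^r$ lies in $U\times\la w_{u,j}\ra$.
After multiplying $g$ by an element of $L_u$ we may therefore assume that $g\in U^r\times\Gamma$.
This group is torsion-free and meets $L_u$ trivially, while a positive power of $g$ lies in $L_u$.
Hence $g=1$, and again $Q=L_u$.

Finally, suppose that $Q\leq V$ and that $u$ is a label of $G\in\cC$, with isomorphism
$\theta:\Gamma_G\to\Gamma_i$. Let $\rho:Q\to\Gamma$ be the projection. By (\ref{eq:labels}), $\rho$ maps $L_u$
isomorphically onto $\theta(\ZZ^r)$. So the kernel of $\rho$ is a finite normal subgroup meeting $L_u$
trivially, and consequently it centralizes $L_u$. This forces its image in $S_r$ to be trivial. Since $E^r$ is
torsion-free, $\rho$ is injective. The projections of $\rho(Q)$ to the factors of $\Gamma$ other than $\Gamma_i$
are finite, hence trivial. It follows that $Q/L_u$ embeds in $\Gamma_i/\theta(\ZZ^r)\simeq G$, so it belongs
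to $\cC$.
\end{proof}

\section{Removing outer automorphisms}
\label{s:rigid}

We next enlarge $H_0$ so as to control its automorphisms. Using torsion to recognize a
rigid subgroup is an idea that goes back to Miller and Schupp \cite{MiS}.

Fix a prime $q>\max\{r,5\}$. Let $R$ be the group generated by the reflections $s_1,s_2,s_3$ in the sides of a
hyperbolic triangle with angles $\pi/2$, $\pi/3$, $\pi/q$. All the elements $s_i$ and $s_is_j$ have finite order,
so every action of $R$ on a tree without inversions fixes a vertex \cite[I.6.5]{Se}.

\begin{lemma}
\label{lemma:triangle}
Every injective homomorphism $\alpha:R\to R$ is an inner automorphism.
\end{lemma}
\begin{proof}
Each $\alpha(s_i)$ is a noncentral involution in a finite dihedral group, so it is a reflection. The three mirrors
meet pairwise, and they have no common point because $\alpha(R)$ is infinite. They bound a triangle with angles
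$\pi/2$, $j\pi/3$, $k\pi/q$, where $j,k\geq 1$. This triangle is a union of chambers of $R$, and its area is at most that
of one chamber. So it is a chamber, and after conjugation $\alpha$ permutes $s_1,s_2,s_3$. The permutation is trivial
because $2,3,q$ are distinct.
\end{proof}

A nonelementary hyperbolic group with no nontrivial finite normal subgroup contains malnormal free subgroups of
every finite rank \cite[Theorem 2.24 and Proposition 2.10]{DGO}. This applies to $R$.

Let $x_0=1,x_1,\dots,x_k$ be distinct elements generating $H_0$, and let $F$ be a free group of rank $2$.
The kernel of the retraction $H_0*F\to H_0$ is the free product of the groups $hFh^{-1}$, $h\in H_0$. So the groups
$x_iFx_i^{-1}$ generate a free subgroup $\Psi$ of this kernel, of rank $2k+2$. Identify $\Psi$ with a malnormal
subgroup of $R$ and define the finitely presented group
$$H=(H_0*F)*_\Psi R.$$
It is generated by $R$ and $x_1,\dots,x_k$.

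\begin{lemma}
\label{lemma:H}
The group $H$ has the following properties.
\begin{enumerate}
\item If $Q\leq H$ contains $L$ as a normal subgroup of finite index, then $Q/L\in\cC$.
\item The centralizer of $F$ in $H$ is trivial.
\item Every injective homomorphism $R\to H$ is conjugate to the inclusion.
\end{enumerate}
\end{lemma}
\begin{proof}
In $H_0*F$ the conjugates of $\Psi$ meet $H_0$ trivially. By ($\star$), $H_0$ is malnormal in $H$. Thus $H_0$ contains the
normalizer of $L$, and (1) follows from Lemma \ref{lemma:extensions}.

Since $\Psi$ is malnormal in $R$, in the Bass--Serre tree of $H$ the group $F$ fixes at most one edge at each vertex of
type $R$. Hence it fixes only one vertex of type $H_0*F$. Its centralizer is therefore contained in $H_0*F$, where
it is trivial. This proves (2).

The image of an injective homomorphism $R\to H$ fixes a vertex. As $H_0*F$ has no element of order $q$, the image is
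conjugate into $R$. Now (3) follows from Lemma \ref{lemma:triangle}.
\end{proof}

\section{Fibrewise connected sums over a torus}
\label{s:sums}

\subsection{A map with many symmetries}

\begin{lemma}
\label{lemma:complex}
There are a finite connected complex $\xX$ with $\pi_1(\xX)=H$, of dimension bounded in terms of $r$, and a map
$f:T\to\xX$ inducing $f_1$, such that $f$ is homotopic to a $G$-invariant map for every $r$-admissible $G\in\cC$.
\end{lemma}
\begin{proof}
Let $\eE$ be a finite $2$-complex with fundamental group $E$, and let $\fF$ be a closed flat manifold with fundamental
group $\Gamma$. Let $\Sigma$ be the manifold of orthonormal $r$-frames in $\RR^{2r+1}$. It is $r$-connected, and
$S_r$ acts freely on it. The compact polyhedron
$$\vV=\big((\eE^r\times\Sigma)/S_r\big)\times\fF$$
has fundamental group $V$. Let $\pP=\pP_1\times\dots\times\pP_r$, where $\pP_j$ is a wedge of circles with fundamental group
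$P_j$. Define a map $\pP\to\vV$ using the product of maps $\pP_j\to\eE$ inducing the inclusions $P_j\leq E$, a constant map
to $\Sigma$, and a map to $\fF$ inducing $\mu$.

Take the mapping cylinder of $\pP\to\vV$. For each generator $b_i$ of $\Phi$, attach a copy of $\pP\times[0,1]$ to $\pP$, one end by
the identity and the other by a map inducing $\varphi_{b_i}$. The result has fundamental group $H_0$. Attaching finitely many
cells of dimensions $1$ and $2$, we obtain a complex $\xX$ with fundamental group $H$.

Let $h_u:T\to\pP$ be the product of the loops $w_{u,1},\dots,w_{u,r}$, and let $f$ be $h_1$, viewed as a map to $\xX$.
Since $\pP$ is aspherical, (\ref{eq:labels}) shows that $h_u$ and $h_{b_iu}$ are homotopic in $\xX$ for all $u$ and $i$.
So $f$ is homotopic to every $h_u$.

Let $u$ be a label of $G\in\cC$, with isomorphism $\theta$. Choose $k\geq 1$ annihilating the translation parts of all elements of
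$G$. By (1) in Lemma \ref{lemma:roots} there is a loop $c:\RR/\ZZ\to\eE$ such that each loop $w_{u,j}$ is freely homotopic in $\eE$ to
$t\mapsto c(kt)$. Since $G$ acts freely on $T$ and $\Sigma$ is $r$-connected, there is a map $\sigma:T\to\Sigma$ which is equivariant with
respect to $G\to S_r$, and $\sigma$ is null-homotopic. Let $\kappa:T/G\to\fF$ induce $\theta$. The map
$$T\to\vV,\qquad \tau\mapsto\big([c(k\tau_1),\dots,c(k\tau_r),\sigma(\tau)],\ \kappa(G\tau)\big)$$
is $G$-invariant. Its first component is homotopic to that of $h_u$ by the choice of $c$ and $\sigma$. The same holds for the second
component, because both maps induce $M_u$ and $\fF$ is aspherical.
\end{proof}

\begin{lemma}
\label{lemma:thickening}
There is an integer $m_0(r)\geq 4$, with $m_0(1)=4$, such that for each $m\geq m_0(r)$ there are a compact parallelizable $m$-manifold $N$
and a smooth map $f$ from $T$ to the interior of $N$ with these properties:
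\begin{enumerate}
\item $\pi_1(N)=H$, and $f$ induces $f_1$,
\item $\partial N$ is connected and $\pi_1(\partial N)\to\pi_1(N)$ is onto,
\item $f$ is homotopic to a $G$-invariant map for every $r$-admissible $G\in\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $r\geq 2$ we replace $\xX$ by a homotopy equivalent simplicial complex of the same dimension, embed it in $\RR^m$ with
$m\geq 2\dim\xX+3$, and take a smooth regular neighbourhood.

Let $r=1$ and $m\geq 4$. Build $N$ from handles of index at most $2$ according to a presentation of $H$. Since
$\pi_1(\SO(m-2))\to\pi_1(\SO(m))$ is onto, the $2$-handles can be framed so that $N$ is parallelizable. The dual handles have index at least $2$,
which gives (2). Let $f$ represent $f_1(1)$. If $u$ is a label of $\ZZ/k\in\cC$, then $f_1(1)$ is conjugate to
$f_u(1)=(w_{u,1},\pm k)\in E\times\ZZ=V$. This is a $k$-th power by (1) in Lemma \ref{lemma:roots}, which gives (3).
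\end{proof}

\subsection{The manifold $X$}

Fix $m\geq m_0(r)$, and let $N$ and $f$ be as in Lemma \ref{lemma:thickening}. The double $B$ of $N$ is a closed orientable manifold with
$\pi_1(B)=H$. Choose a Riemannian metric on $B$, an orthonormal framing over $N$, and a number $\varepsilon>0$ smaller than the injectivity radius.

By \cite[Theorem 1.1 and the concluding remarks]{BL} there is a closed orientable hyperbolic $m$-manifold $Y$ whose isometry group is trivial.
The group $K=\pi_1(Y)$ is torsion-free and has trivial center, and by Mostow rigidity all its automorphisms are inner.
Let $Y_0$ be the complement of an open ball in $Y$.

Let $h$ be a smooth map from a manifold $M$ to the interior of $N$. The framing defines an embedding
$$M\times D^m\to M\times B,\qquad (x,v)\mapsto(x,\exp_{h(x)}\varepsilon v).$$
Remove the images of the open discs and glue in $M\times Y_0$ along $M\times S^{m-1}$. This produces a smooth bundle $X(h)\to M$ with fibre
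$B\,\sharp\,Y$. The construction commutes with pullbacks. Applying it over $M\times[0,1]$ we see that homotopic maps give isomorphic bundles.
We define
$$X=X(f).$$
This is a closed orientable manifold of dimension $n=m+r$.

\begin{lemma}
\label{lemma:existence}
Every member of $\cC$ acts smoothly and freely on $X$.
\end{lemma}
\begin{proof}
Let $G\in\cC$ be $r$-admissible. Then $f$ is homotopic to the composition of $T\to T/G$ with a smooth map $h$ from $T/G$ to the interior of $N$.
So $X$ is diffeomorphic to the fibre product $T\times_{T/G}X(h)$, on which $G$ acts freely through the first factor.
\end{proof}

\section{Finite groups acting on $X$}
\label{s:actions}

\subsection{Automorphisms of the fundamental group}

Write $Z=\pi_1(T)=\ZZ^r$. Since $m\geq 4$, van Kampen's theorem gives
$$\pi:=\pi_1(X)=W_1*_\Delta W_2,\qquad W_1=H\times Z,\qquad W_2=K\times\Delta,$$
where $\Delta=\{(f_1(z),z)\mid z\in Z\}\leq W_1$. The centers of $W_1$ and $W_2$ are $Z$ and $\Delta$ respectively.
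The subgroup $\Pi=\la H,K\ra$ is normalized by $\Delta$, and $\Pi$ and $\Delta$ generate $\pi$. Hence $\Pi$ is normal in $\pi$.

Let $v_1,v_2$ be the adjacent vertices of the Bass--Serre tree of $\pi$ with stabilizers $W_1,W_2$. Edge stabilizers are abelian, so a nonabelian
subgroup of $\pi$ fixes at most one vertex. In particular each $W_i$ is its own normalizer.

\begin{lemma}
\label{lemma:automorphisms}
Let $\alpha\in\Aut(\pi)$.
\begin{enumerate}
\item The composition of $\alpha$ with some inner automorphism preserves $W_1$ and $W_2$.
\item If $\alpha$ preserves $W_1$, then it induces an inner automorphism of $W_1/Z=H$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\alpha(R)$ fixes a vertex and is generated by elements of finite order. Since $W_2$ and $Z$ are torsion-free, $\alpha(R)$ is conjugate
into $H$. By (3) in Lemma \ref{lemma:H}, after composing with an inner automorphism we may assume that $\alpha$ is the identity on $R$.

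The only vertex fixed by $F$ is $v_1$, so by (2) in Lemma \ref{lemma:H} the centralizer of $F$ in $\pi$ is $Z$. Now $\alpha$ is the identity on $F$ and on
each $x_iFx_i^{-1}$, because these groups lie in $R$. It follows that $\alpha(Z)=Z$ and $\alpha(x_i)\in x_iZ$. Thus $\alpha(W_1)=W_1$ and
\begin{equation}
\label{eq:lambda}
\alpha(h)=(h,\lambda(h))\qquad\text{for }h\in H,
\end{equation}
where $\lambda:H\to Z$ is a homomorphism. If the original automorphism preserved $W_1$, then the inner automorphism we used is conjugation by an
element of $W_1$. This proves (2).

We claim that $\alpha(W_2)$ fixes a vertex. This group is isomorphic to the fundamental group of the closed orientable aspherical $n$-manifold $T\times Y$.
If it fixed no vertex, its vertex stabilizers would have infinite index, so their $n$-th homology would vanish. Its edge stabilizers are free abelian
of rank at most $r<n-1$, so their $(n-1)$-th homology vanishes. The Mayer--Vietoris sequence for the action on the tree would give $H_n(T\times Y;\ZZ)=0$,
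which is false.

The vertex fixed by $\alpha(W_2)$ is not in the orbit of $v_1$, because $\alpha$ preserves $W_1$ and $W_2$ is not conjugate into $W_1$. So
$\alpha(W_2)\leq gW_2g^{-1}$ for some $g$. The same argument applies to $\alpha^{-1}$. Hence the group $\alpha^{-1}(gW_2g^{-1})$ contains $W_2$ and is contained in
a conjugate of $W_2$, which must be $W_2$ itself. Therefore $\alpha(W_2)=gW_2g^{-1}$.

It remains to show that $gv_2$ is adjacent to $v_1$, for then a conjugation by an element of $W_1$ gives (1). By (\ref{eq:commutator}) we have
$\lambda\circ f_1=0$. So (\ref{eq:lambda}) shows that the normal subgroup $\alpha(H)$ of $W_1$ meets $\Delta$ trivially. It therefore acts freely on the edges
at $v_1$. The stabilizer of each edge at $gv_2$ is the center $\alpha(\Delta)$ of $\alpha(W_2)$, so $\alpha(K)$ acts freely on the edges at $gv_2$.

Consequently, the translates of the segment $[v_1,gv_2]$ under $\alpha(\Pi)$ form an embedded, possibly subdivided, copy of the Bass--Serre tree of
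$\alpha(H)*\alpha(K)$. Indeed, the natural map from the latter tree is locally injective, hence injective. Its image is the unique minimal subtree invariant under
$\alpha(\Pi)$. Since $\alpha(\Pi)$ is normal, this subtree is invariant under $\pi$, so it is the whole tree. An interior vertex of $[v_1,gv_2]$ would then have
valence $2$. But all vertices have infinite valence, so the segment is an edge.
\end{proof}

\subsection{Lifts to the universal cover}

Let a finite group $G$ act continuously and effectively on $X$. The lifts of its elements to the universal cover $\wt X$ form a group $\wt G$, and there is an
exact sequence
$$1\to\pi\to\wt G\to G\to 1.$$
The next lemma is a version of Borel's theorem (compare \cite{CR,DS}). We include the proof.

\begin{lemma}
\label{lemma:Borel}
No element of $\wt G\setminus\pi$ of prime order centralizes $\pi$.
\end{lemma}
\begin{proof}
Collapsing the complement of $Y_0$ in each fibre gives a map $\phi:X\to T\times Y$ of degree $\pm1$. Let $\wt\phi:\wt X\to\RR^r\times\mathbb{H}^m$ be a lift.
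Suppose that $\gamma\in\wt G\setminus\pi$ has prime order $p$ and centralizes $\pi$, and let $g\in G$ be its image. All the maps $\wt\phi\circ\gamma^i$ are equivariant
with respect to $\phi_*:\pi\to\pi_1(T\times Y)$. Their target has nonpositive curvature, so we may take their pointwise center of mass. It descends to a map
$\phi':X\to T\times Y$, which is homotopic to $\phi$ along geodesics and satisfies $\phi'\circ g=\phi'$. In particular $g$ preserves the orientation, and $\phi'$ factors
through $\overline X=X/\la g\ra$.

We use \v Cech cohomology with coefficients in $\ZZ/p$. The fixed point set $X^g$ is a proper closed subset of the connected manifold $X$, so $H^n(X^g)=0$.
Hence $H^n_c(O)\to H^n(\overline X)$ is onto, where $O=(X\setminus X^g)/\la g\ra$. The space $O$ is a union of oriented topological $n$-manifolds, so $H^n_c(O)$ is generated by the
orientation classes of small balls. Each such ball lifts to $p$ balls in $X$, with compatible orientations. Therefore $H^n(\overline X)\to H^n(X)$ is zero, and $p$ divides the degree
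of $\phi'$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:no-more}
The group $G$ belongs to $\cC$.
\end{lemma}
\begin{proof}
Let $Q\leq\wt G$ consist of the elements that normalize both $W_1$ and $W_2$. By (1) in Lemma \ref{lemma:automorphisms}, $Q$ maps onto $G$. Also $Q\cap\pi=W_1\cap W_2=\Delta$, so
$Q/\Delta\simeq G$. The group $Q$ acts on $W_1/Z=H$ by inner automorphisms, by (2) in the same lemma, and $H$ has trivial center. We obtain a homomorphism
$$\psi:Q\to H$$
which maps $\Delta$ isomorphically onto $L$. Its kernel $Q_0$ is a finite normal subgroup of $Q$ that meets $\Delta$ trivially, so $Q_0$ centralizes $\Delta$.

We claim that every $\gamma\in Q_0$ centralizes $\pi$. Conjugation by $\gamma$ sends $h\in H$ to $(h,\lambda(h))$ for some homomorphism $\lambda:H\to Z$. By (\ref{eq:commutator}) it fixes $L$
pointwise. It also fixes $\Delta$, so it fixes $Z\leq L\Delta$. Then $\gamma^k$ sends $h$ to $(h,k\lambda(h))$. Since $\gamma$ has finite order, $\lambda=0$, and $\gamma$ centralizes $W_1$.
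Next, $\gamma$ acts trivially on $W_2/\Delta=K$, because $\Aut(K)\simeq K$ is torsion-free. So it acts on $W_2$ through a homomorphism $K\to\Delta$, which vanishes for the same reason as $\lambda$.
This proves the claim.

By Lemma \ref{lemma:Borel}, $Q_0$ is trivial. Hence $G\simeq\psi(Q)/L$, which belongs to $\cC$ by (1) in Lemma \ref{lemma:H}.
\end{proof}

Lemmas \ref{lemma:existence} and \ref{lemma:no-more} prove Theorem \ref{thm:realization}.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:orders}}
\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

Let $X$ be a closed manifold such that $\Diff(X)$ is Jordan. The collection $\gG(X)$ is closed under taking subgroups. It satisfies $\jJ(C,d)$ for some $C$ and $d$ by Theorem \ref{thm:MS},
and it is recursively enumerable by Lemma \ref{lemma:re}.

Conversely, suppose that $\cC$ satisfies (1), (2) and (3), and let $r$ be given by Lemma \ref{lemma:admissible}. For every $n\geq m_0(r)+r$, Theorem \ref{thm:realization} gives a closed
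$n$-manifold $X$ on which all members of $\cC$ act smoothly and freely, and on which no other finite group acts continuously and effectively. Thus $\gG(X)=\cC$, and $\Diff(X)$ is Jordan by (2).

\subsection{Proof of Theorem \ref{thm:orders}}

The set of orders of the periodic diffeomorphisms of a closed manifold is closed under taking divisors, and it is recursively enumerable by Lemma \ref{lemma:re}.
Conversely, let $\nN$ be a nonempty set with these two properties. Every finite subgroup of $\QQ/\ZZ$ is $1$-admissible, so Theorem \ref{thm:realization} applies to
$\cC=\{\ZZ/k\mid k\in\nN\}$ with $r=1$ and $m=n-1\geq 4$. This gives the required manifold.

\end{document}
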